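\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\D}{{\rm d}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\LL}{{\cal L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eop}{\hfill$\Box$\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\begin{center}
{\Large\bf Dynamical scaling without Schr\"odinger-invariance\\[1mm]
in two-dimensional phase-ordering kinetics}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The ageing of a two-dimensional ferromagnet quenched from infinite to zero
temperature is studied in the sharp-interface description: the domain walls of
independent spins on the triangular lattice move with a velocity equal to their
curvature. The dynamical scaling hypothesis is proved for this model. The density
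of walls is of order $t^{-1/2}$, and all multi-time spin correlators have a
scaling limit, which is non-trivial and has dynamical exponent $z=2$. The
autocorrelation with the initial state decays as $t^{-5/8+o(1)}$. Hence
$\lambda=5/4$, the value conjectured by Fisher and Huse.

The linear response is also analysed. Its space integral behaves as
$s^{-1/2}(t/s)^{-1/8+o(1)}$, and its spatial profile is incompatible with
Galilei-covariance. In this model, dynamical scaling therefore extends neither to
Schr\"odinger-invariance nor to its supersymmetric extensions.
\end{abstract}

\noindent\underline{PACS:} 05.70.Ln, 64.60.Ht, 64.60.ah, 11.25.Hf\\
\underline{Keywords:} phase-ordering kinetics, ageing, Schr\"odinger-invariance,
curve-shortening flow, critical percolation

\section{Introduction}

Scale-invariance is often only one part of a larger symmetry. At an equilibrium
critical point it is usually accompanied by conformal invariance (see \cite{Naka}
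for the present state of this question in unitary field theory). When time scales
as the square of a length, the corresponding candidate is the Schr\"odinger
algebra \cite{Henk94}. Besides translations, rotations and the mass $\cal M$, it
contains
\begin{align}
X_0&=-t\partial_t-\tfrac12\,\rr\cdot\nabla-\tfrac x2 &&\text{dilatation}\nonumber\\
Y_{1/2}&=-t\nabla-{\cal M}\rr &&\text{Galilei boosts}\label{gen}\\
X_1&=-t^2\partial_t-t\,\rr\cdot\nabla-\tfrac{\cal M}2\,\rr^2-xt &&\text{special transformation.}\nonumber
\end{align}
Henkel and Unterberger \cite{HU} constructed supersymmetric extensions of this
algebra, with ageing in phase-ordering kinetics as one of their motivations. They
asked whether such symmetries occur in models richer than the free particle.
Behind this lies a more basic question: which of the generators (\ref{gen}) are
symmetries of a coarsening ferromagnet?

Let $\sigma(x,t)$ be the non-conserved order parameter after a quench from a
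disordered state at $t=0$. Let $C(t,s;\rr)=\E[\sigma(\rr,t)\sigma(0,s)]$, and let
$R(t,s;\rr)$ be the response at time $t$ to a magnetic field at time $s$. The
theory of ageing rests on three statements about these functions.

1. The first is the {\em dynamical scaling hypothesis} \cite{Bray}, that is,
covariance under $X_0$ at late times. Domains should grow as $t^{1/2}$, and
$C(t,s;\rr)\simeq F(t/s,\rr/\sqrt s)$. This can be checked in solvable cases such
as the Glauber-Ising chain and the spherical model. For a scalar order parameter
in $d\ge2$ dimensions we know of no proof. The rigorous results concern one-sided
bounds on coarsening rates \cite{KO}, single droplets \cite{LST}, or the stage at
which the interfaces form \cite{HLR}.

2. Second, the memory of the initial state should fade as
$C(t,0;0)\sim t^{-\lambda/2}$, with a new exponent $\lambda$. Fisher and Huse
\cite{FH} argued from the percolation structure of the initial state that
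$\lambda\le5/4$ in $d=2$, and conjectured equality. Simulations give values close
to $5/4$, while an approximate closure gives $1.2887$ \cite{LM,Bray}.

3. Third, {\em local scale-invariance} \cite{HPGL,Henk02,PH} asserts that the
response is covariant under $Y_{1/2}$ and $X_1$ as well. This leads to
\begin{equation}\label{lsi}
R(t,s;\rr)\propto s^{-1-a}\Big(\frac ts\Big)^{1+a'-\lambda_R/2}
\Big(\frac ts-1\Big)^{-1-a'}\exp\Big(-\frac{\cal M}2\frac{\rr^2}{t-s}\Big),
\end{equation}
where one expects $a=1/2$ \cite{BBK} and $\lambda_R=\lambda$. Simulations of the
Ising model have been found to agree with (\ref{lsi}) \cite{HP}, whereas an
approximate analytical treatment finds deviations \cite{Maz}.

We shall decide all three statements for the standard sharp-interface model in
$d=2$, where the walls obey the Allen-Cahn law \cite{AC}, velocity equal to
curvature. The outcome is listed in table~\ref{tab}. The first two statements
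hold and the third fails.

\begin{table}[h]
\caption{\small Results for curvature-driven coarsening in two dimensions.\label{tab}}
\begin{center}
\begin{tabular}{|l|l|c|}\hline
quantity & behaviour & Theorem\\ \hline
density of walls & of order $t^{-1/2}$ & 1\\
multi-time correlators & scaling limit exists, $z=2$ & 2\\
autocorrelator $C(t,0;0)$ & $t^{-5/8+o(1)}$ & 3\\
space-integrated response & $s^{-1/2}(t/s)^{-1/8+o(1)}$ & 4\\
profile of the response & not Galilei-covariant & 4\\ \hline
\end{tabular}
\end{center}
\end{table}

The closest earlier work is that of Arenzon, Bray, Cugliandolo and Sicilia
\cite{ABCS}. They combined two facts: every closed wall loses area at the same
rate, and the initial walls are those of critical percolation. This gave the
distribution of enclosed areas, in scaling form. We start from the same two
facts. Spin correlators, however, depend on the positions of the walls, and on
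large scales the initial walls are fractal curves which touch themselves. Lauer
\cite{Lauer} treated rough Jordan curves, and our Proposition~3.1 is a variant of
his length estimate with a different proof. Self-touching limits require a
stability estimate for the flow, which is Proposition~4.1.

Section~2 defines the model and states the published results that we use. The
growth law is derived in section~3 and dynamical scaling in section~4. In
section~5 we compute $\lambda$. Section~6 treats the response function, and
section~7 concludes. Appendix~A proves the stability estimate, and appendix~B a
counting estimate needed in section~5.

\section{Curvature-driven coarsening from a disordered state}

We write $B(x,r)$ for a disc and $|A|$ for the area of a set. The positive
constants $c,K$ may change from line to line, and $f\asymp g$ means
$cg\le f\le Kg$.

\subsection{Motion of a single wall}

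A {\em loop} is a polygonal or smooth Jordan curve $\gamma$, with interior
$\Omega(\gamma)$. We use the following facts on the curve-shortening flow
\cite{GH,Gray,EH,Lauer}.

\begin{itemize}
\item[(F1)] There is a unique family of smooth loops $\gamma_t$, for
$0<t<T(\gamma):=|\Omega(\gamma)|/2\pi$, which solves
$\partial_tX=\partial_\ell^2X$ and tends to $\gamma$ uniformly, with bounded
length, as $t\to0$. Here $\ell$ is the arc length. Let $\Omega_t(\gamma)$ be the
interior of $\gamma_t$, taken to be empty for $t\ge T$. Then
$|\Omega_t|=(|\Omega|-2\pi t)_+$.
\item[(F2)] Disjoint loops stay disjoint and keep their nesting.
\end{itemize}

A loop is {\em alive} at time $t$ if $T>t$. Its initial diameter is then at least
$\sqrt{8t}$. Define the pseudo-distance
$\Delta(\gamma,\gamma'):=\sup_{t\ge0}|\Omega_t(\gamma)\triangle\Omega_t(\gamma')|$.
Approximating the smaller domain from inside, we get from (F1) and (F2)
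\begin{equation}\label{nest}
\Omega(\gamma)\subset\Omega(\gamma')\quad\Longrightarrow\quad
\Delta(\gamma,\gamma')\le|\Omega(\gamma')\setminus\Omega(\gamma)|.
\end{equation}
A circle of radius $r$ shrinks to radius $\sqrt{r^2-2t}$. Comparison with circles
gives
\begin{equation}\label{circ}
{\rm dist}(x,\gamma)>\sqrt{2t}\quad\Longrightarrow\quad
\one_{\Omega_t(\gamma)}(x)=\one_{\Omega(\gamma)}(x).
\end{equation}

Let $\theta$ be the tangent angle and $\kappa=\partial_\ell\theta$ the curvature.
Then $\partial_t\,\D\ell=-\kappa^2\D\ell$ and
$\partial_t\theta=\partial_\ell^2\theta$. The equation
\begin{equation}\label{lin}
\partial_tu=\partial_\ell^2u+\kappa^2u
\end{equation}
governs infinitesimal normal displacements of the wall. It is also satisfied by
$u=\partial_\ell f$ whenever $\partial_tf=\partial_\ell^2f$, and in particular by
$\kappa$. For its solutions, scalar or vector-valued, $\int u\,\D\ell$ is
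constant and $\int|u|\,\D\ell$ does not increase. We write $\LL_t$ for the length
of $\gamma_t$ and $\Theta_t=\int|\kappa|\,\D\ell$; both are set to zero for
$t\ge T$. Thus $\LL'=-\int\kappa^2\D\ell$, and $\Theta$ does not increase.

\subsection{The initial state}

Tile the plane by regular hexagons of unit area, and shift the tiling by a vector
chosen uniformly in one hexagon. Give the hexagons independent spins $\pm1$ with
equal probabilities. This is the Ising model at infinite temperature, and also
critical site percolation on the triangular lattice. Almost surely the domain
walls are disjoint loops, and every disc is surrounded by infinitely many of them.
We call $H_0$ the hexagon containing the origin.

For $j=2,4$ and $1\le r<b$, let $\pi_j(r,b)$ be the probability that $j$ disjoint
pieces of wall cross the annulus $r<|x|<b$. Up to a bounded factor, this is the
probability of $j$ arms of alternating signs. We put $\pi_j=1$ for $b\le r$, and
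$\pi_2(r,b):=r\,\pi_2(1,b)$ for $r<1$. The following results are known.

\begin{itemize}
\item[(P1)] The mean number of disjoint pieces of wall crossing $r<|x|<2r$ is
bounded \cite{AB}. Changing $r$ or $b$ by a bounded factor changes $\pi_j$ by a
bounded factor, and $\pi_j(r,b')\asymp\pi_j(r,b)\pi_j(b,b')$ for
$1\le r\le b\le b'$ \cite{Kest,Nolin}.
\item[(P2)] Let $\alpha_2=1/4$ and $\alpha_4=5/4$. For all $\eps>0$ and
$1\le r\le b$ one has \cite{SW,Nolin}
\[
c_\eps(r/b)^{\alpha_j+\eps}\le\pi_j(r,b)\le K_\eps(r/b)^{\alpha_j-\eps}.
\]
\item[(P3)] Arms can be prolonged at a bounded cost, by separation of arms and
the Russo-Seymour-Welsh estimates \cite{Kest,Nolin}. Fix a finite system of
signed tubes outside the unit disc. Tubes of opposite signs are disjoint, and $j$
tubes start on the unit circle with alternating signs. For large $b\ge2r$, with
probability at least $c\,\pi_j(r,b)$, there are $j$ alternating arms across the
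annulus which continue as connected paths of the prescribed signs along all the
tubes, magnified by $b$. Here $c$ depends only on the tubes. For large $r$ one
may prescribe tubes at the inner end too, magnified by $r$. For $r=1$ one may
require the arms to start at neighbours of $H_0$.
\item[(P4)] The collection of all walls, rescaled by $1/L$, converges in law as
$L\to\infty$ to a rotation-invariant limit \cite{Smir,CN}. We use this in the
following form. Fix $b$, $\eps$ and a rotation. For large $L,L'$, the ensemble
rescaled by $1/L$ and the rotated ensemble rescaled by $1/L'$ can be coupled so
that, with probability at least $1-\eps$, every wall of either ensemble which
lies in $B(0,b)$ is within distance $\eps$ of a wall of the other. The distance
is the uniform one, up to reparametrization.
\end{itemize}

For a translation-invariant functional $G\ge0$ of a loop, let $\nu(G)$ be the
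mean of $\sum G(\gamma)$ over the walls whose centroid lies in a given unit
square. If $f(\gamma,x)\ge0$ is invariant under joint translations, stationarity
gives
\begin{equation}\label{mt}
\nu\Big(\int f(\gamma,x)\,\D^2x\Big)=\E\sum_\gamma f(\gamma,0).
\end{equation}

\head{Definition 1.} {\it Let every wall move according to (F1), and let
$\sigma_\gamma$ be the initial spin just inside the wall $\gamma$. The
{\em order parameter} is $\sigma(x,t):=\sigma_\gamma$, where $\gamma$ is the
innermost wall with $x\in\Omega_t(\gamma)$.}\medskip

This is well-defined by (F2) and (\ref{circ}). The signs alternate along a chain
of nested walls. Hence, for any wall $\Gamma$ surrounding the closed disc of
radius $\sqrt{2t}$ about $x$,
\begin{equation}\label{sum}
\sigma(x,t)=\sigma_\Gamma+2\sum_{\gamma\ {\rm inside}\ \Gamma}
\sigma_\gamma\one_{\Omega_t(\gamma)}(x).
\end{equation}
For the same reason, an even number of spins satisfies
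\begin{equation}\label{prod}
\prod_{i=1}^{2p}\sigma(x_i,t_i)=\prod_\gamma(-1)^{\#\{i\,:\,x_i\in\Omega_{t_i}(\gamma)\}}.
\end{equation}
Correlators of an odd number of spins vanish by spin reversal.

\section{The growth law}

\head{Definition 2.} {\it Let $M(\gamma,r)$ be the least number of arcs of
diameter at most $r$ into which $\gamma$ can be cut. For $0<s\le t$, let
$n(t,s):=\nu(\LL_s\one_{T>t})$. This is the length per unit area, at time $s$, of
the walls that will be alive at time $t$. The {\em density of walls} is
$n(t):=n(t,t)$.}

\head{Proposition 3.1.} {\it Let $r_k=2^{-k}\sqrt t/4$. Every loop satisfies}
\begin{equation}\label{len}
\LL_t\le2\sum_{k\ge0}16^{-k}r_k\,M(\gamma,r_k),\qquad
\Theta_t\le\sqrt{2/t}\;\LL_{t/2}.
\end{equation}

\noindent{\bf Proof.} We may assume $t<T$. Fix $r$ and put $M=M(\gamma,r)$. The
polygon through the cutting points has length at most $rM$ and lies within
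uniform distance $r$ of $\gamma$. At any sufficiently small positive time there
is thus a smooth closed curve $\bar X$ of length at most $rM$ with
$|X-\bar X|\le2r$. Evolve it by the linear equation
$\partial_t\bar X=\partial_\ell^2\bar X$, where $\ell$ is the arc length of $X$.
The maximum principle preserves $|X-\bar X|\le2r$. Since $\partial_\ell\bar X$
solves (\ref{lin}), the length of $\bar X$ does not increase. Integration by
parts gives
\[
\LL=\int\partial_\ell X\cdot\partial_\ell\bar X\,\D\ell
-\int\partial_\ell^2X\cdot(X-\bar X)\,\D\ell
\le rM+2r\sqrt{\LL\,|\LL'|}\le rM+\tfrac12\LL-2r^2\LL'.
\]
Hence $\LL_u\le2rM+e^{-(u-s)/4r^2}\LL_s$ for $0<s<u\le t$. Apply this with
$u=4^{-k}t$, $s=u/4$ and $r=r_k$. The exponential is then $e^{-3}<1/16$, and
iteration gives the first inequality. For the second, average
$\Theta_t\le\Theta_u\le\sqrt{\LL_{t/2}|\LL'_u|}$ over $t/2<u<t$ and use the
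Cauchy-Schwarz inequality. \eop

\head{Proposition 3.2.} {\it For $b\ge2$ and $0<r\le b/2$,}
\begin{equation}\label{tort}
\nu\big(M(\gamma,r)\,\one_{{\rm diam}\,\gamma\ge b}\big)\le Kr^{-2}\pi_2(r,b)
\le Kr^{-2}(r/b)^{1/5}.
\end{equation}

\noindent{\bf Proof.} We argue as in \cite{AB}. Let $r\ge1$. Cut $\gamma$ each
time it reaches distance $r/2$ from the previous cut. Every arc except the last
crosses the annulus $r/8<|x-z|<r/4$, for all $z$ within $r/8$ of its starting
point. Therefore $M(\gamma,r)\le Kr^{-2}\int N_\gamma(z)\,\D^2z$, where
$N_\gamma(z)$ counts the crossings of this annulus by $\gamma$.

By (\ref{mt}) it remains to bound the mean number of crossings, for $z=0$, by
walls of diameter at least $b$. Such a wall also crosses $2r<|x|<b/2$. Given the
shift of the tiling, the two annuli involve disjoint sets of hexagons, so (P1)
gives the bound $K\pi_2(r,b)$. For $r<1$ use $M(\gamma,r)\le KM(\gamma,1)/r$.
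The last inequality is (P2). \eop

\head{Theorem 1.} {\it There is an $s_0$ such that for $t\ge s\ge s_0$}
\begin{equation}\label{dens}
n(t,s)\asymp s^{-1/2}\,\pi_2(\sqrt s,\sqrt t\,).
\end{equation}
{\it In particular $n(t)\asymp t^{-1/2}$, and $\nu(\Theta_t)\le K/t$ for large $t$.}

\medskip\noindent{\bf Proof.} Use (\ref{len}) at time $s$ and (\ref{tort}) with
$b=\sqrt{8t}$. This bounds $n(t,s)$ by
$K\sum_k16^{-k}r_k^{-1}\pi_2(r_k,\sqrt{8t})$, with $r_k=2^{-k}\sqrt s/4$. The
upper bound follows since $\pi_2$ increases with its first argument. The bound on
$\nu(\Theta_t)$ then follows from (\ref{len}).

For the lower bound, take $x_\pm=(\pm5\sqrt s,0)$ and consider the following
event. Each disc $B(x_\pm,2\sqrt s)$ is surrounded by a small circuit of sign
$\pm$. These circuits are joined to two arms which cross
$10\sqrt s<|x|<20\sqrt t$. The plus arm ends in a plus circuit around a disc of
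radius $2\sqrt t$, and the minus arm ends in a minus circuit around all the rest.
By (P3) and (P1) the probability is at least $c\,\pi_2(\sqrt s,\sqrt t)$.

On this event, the outer boundary $\gamma$ of the plus cluster is alive at time
$t$. It has $B(x_+,2\sqrt s)$ inside and $B(x_-,2\sqrt s)$ outside. By
(\ref{circ}), $\gamma_s$ crosses the segment $[x_-,x_+]$. By stationarity the
mean number of such crossings is at most $10\sqrt s\,n(t,s)$. \eop

Counting the crossings of a segment in the same way, we find for large $t$
\begin{equation}\label{porod}
\Prob\big(\sigma(x,t)\ne\sigma(y,t)\big)\le|x-y|\,n(t)\le K|x-y|/\sqrt t.
\end{equation}

\section{Dynamical scaling}

The shape of a domain does not determine its future in a stable way. Two discs
which nearly touch move apart, but they merge if they are joined by a neck,
however thin. The next proposition shows that the homotopy class of the wall
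records all such necks that matter.

Let ${\cal T}_0$ be a tiling by equilateral triangles of side $1$, and let
${\cal T}_j$ be its subdivision into triangles of side $2^{-j}$. A polygonal loop
is in {\em general position} with respect to a tiling if it avoids the vertices
and meets the edges in finitely many points, at each of which it crosses. Put
\[
S_k(\gamma):=\sum_{j\ge k}4^{-j}M(\gamma,2^{-j}).
\]

\head{Proposition 4.1.} {\it Let $\gamma,\gamma'$ be polygonal loops in general
position with respect to all ${\cal T}_j$. Suppose they are freely homotopic in
the complement of the vertices of ${\cal T}_k$. Then
$\Delta(\gamma,\gamma')\le K\big(S_k(\gamma)+S_k(\gamma')\big)$, with an absolute
constant $K$.}\medskip

The proof is given in appendix~A. Because of the random shift, our walls are
almost surely in general position.

\head{Theorem 2.} {\it For all $t_1,\ldots,t_N>0$, the limit
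\begin{equation}\label{scal}
{\cal C}_N(x_1,t_1;\ldots;x_N,t_N):=\lim_{L\to\infty}\E\prod_{i=1}^N\sigma(Lx_i,L^2t_i)
\end{equation}
exists, locally uniformly in the $x_i$. It is invariant under spatial
translations, rotations and the dilatations $(x,t)\mapsto(bx,b^2t)$. In
particular
\[
\lim_{s\to\infty}C(ys,s;\sqrt s\,\rr)=F(y,\rr).
\]
The function $F$ is non-trivial: $F(1,\rr)\ge1-K|\rr|$, while $F(1,\rr)\to0$ as
$|\rr|\to\infty$ and $F(y,0)\to0$ as $y\to\infty$.}

\medskip\noindent{\bf Proof.} Let $N$ be even. The field $\sigma(Lx,L^2t)$ is the
order parameter of the walls rescaled by $1/L$, and we work with these. Restrict
the $x_i$ to a disc $B(0,b_0)$, and put $\eta=\sqrt{8\min t_i}$. Call a wall
{\em relevant} if its diameter is at least $\eta$ and it comes within
$b_0+\sqrt{2\max t_i}$ of the origin. By (\ref{circ}), the other walls contribute
a factor $1$ to (\ref{prod}).

Given $\delta>0$, we choose $b$, then $k$, then a small $\eps$. For all large
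$L$, each of the following will hold with probability at least $1-\delta$.

\begin{itemize}
\item[(a)] All relevant walls lie in $B(0,b)$. This follows from (P2). We now
call a wall {\em large} if it lies in $B(0,b+1)$ and has diameter at least
$\eta/2$.
\item[(b)] The sum of $S_k(\gamma)$ over the large walls is at most $\delta$.
Indeed, by (\ref{tort}) its mean is at most $Kb^2(2^{-k}/\eta)^{1/5}$.
\item[(c)] No large wall comes within $\eps$ of a vertex of ${\cal T}_k$. This
follows from (P2), since finitely many vertices are concerned.
\item[(d)] No two large walls are within uniform distance $2\eps$ of each other.
Otherwise, for every $z$ within $\eps$ of one of them, four pieces of wall cross
$4\eps<|x-z|<\eta/5$. The points $z\in B(0,b+2)$ with this property then cover an
area of at least $c\eps\eta$. By (P2) their mean area is at most
$Kb^2(\eps/\eta)^{6/5}$. So (d) fails with probability $O(\eps^{1/5})$.
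\end{itemize}

Couple two ensembles, with large $L$ and $L'$, by (P4). Suppose that the coupling
succeeds and that (a)--(d) hold for both. Pair a wall of the first ensemble with
a wall of the second if they are within distance $\eps$ and one of them is
relevant. Both are then large. Every relevant wall belongs to a pair, and by (d)
no wall belongs to two. By (c), the linear homotopy between paired walls avoids
the vertices of ${\cal T}_k$. Proposition~4.1 and (b) give
$\sum_{\rm pairs}\Delta(\gamma,\gamma')\le K\delta$.

The two products (\ref{prod}) agree unless some $x_i$ lies in
$\Omega_{t_i}(\gamma)\triangle\Omega_{t_i}(\gamma')$ for some pair. Hence the
correlators at $L$ and $L'$ differ by $O(\delta)$ in $L^1(B(0,b_0)^N)$. They form
a Cauchy family, which is equicontinuous by (\ref{porod}), and (\ref{scal})
follows. Rotating the second ensemble gives rotation-invariance. Invariance under
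dilatations follows from the existence of the limit.

The bound on $F(1,\rr)$ is (\ref{porod}). If no wall crosses $\sqrt{2s}<|x|<b$,
then by (\ref{circ}) $\sigma(0,s)$ is determined by the hexagons meeting
$B(0,b)$. If no wall crosses $2b<|x|<\sqrt{2t}$, then the walls meeting $B(0,2b)$
are dead at time $t$, and $\sigma(0,t)$ is determined by the hexagons meeting the
exterior of that disc. Multiply each spin by the indicator of the corresponding
event. Given the shift, the resulting variables are centred, and they are
independent when they involve disjoint regions. Taking $b=|\rr|/3$ for two spins
at equal times, and $b=(st)^{1/4}$ for two spins at the origin, we obtain the two
decay statements from (P2). \eop

\section{The autocorrelation exponent}

Let $\sigma^\pm$ be the order parameters obtained by setting the initial spin of
$H_0$ to $\pm1$, and define the {\em damage}
\[
D_t:=\{x:\sigma^+(x,t)\ne\sigma^-(x,t)\}.
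\]
The two initial states have the same walls, except for those which touch $H_0$.
These form two sets ${\cal S}^\pm$, with at most three elements each. Away from
$H_0$ they consist of the same arcs, at most three in number, which we call
{\em excursions}. Let $\rho\ge2$ be the least radius such that all excursions,
except possibly one, lie in the closed disc of radius $\rho$ about the origin.
Two excursions give four pieces of wall, so $\Prob(\rho>r)\le\pi_4(2,r)$.

\head{Proposition 5.1.} {\it For $t\ge1$ one has $C(t,0;\rr)=\Prob(\rr\in D_t)$
and $|D_t|\le K\min(t,\rho^2)$. Away from the walls,}
\begin{equation}\label{dam}
\one_{D_t}=\sum_{\gamma\in{\cal S}^+}\sigma_\gamma\one_{\Omega_t(\gamma)}
-\sum_{\gamma\in{\cal S}^-}\sigma_\gamma\one_{\Omega_t(\gamma)}.
\end{equation}

\noindent{\bf Proof.} We first show $\sigma^+\ge\sigma^-$. Displace every wall of
$\sigma^-$ slightly towards its plus side. The walls of both states then form one
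family of disjoint loops. By (F2), the pair $(\sigma^-,\sigma^+)$ at a point
$(x,t)$ equals the pair found initially just inside the innermost loop of this
family that contains $x$ at time $t$. The pair $(+,-)$ is absent at time zero, so
it never occurs. In a bounded region only finitely many walls matter, and by
(\ref{nest}) we may let the displacement tend to zero. Thus
$\sigma^+\ge\sigma^-$ almost everywhere, and hence everywhere off the walls.

It follows that
$C(t,0;\rr)=\frac12\E[\sigma^+(\rr,t)-\sigma^-(\rr,t)]=\Prob(\rr\in D_t)$.
Equation (\ref{dam}) follows from (\ref{sum}). Integrating it gives the exact
formula
\begin{equation}\label{area}
|D_t|=\sum_{{\cal S}^+}\sigma_\gamma\big(|\Omega(\gamma)|-2\pi t\big)_+
-\sum_{{\cal S}^-}\sigma_\gamma\big(|\Omega(\gamma)|-2\pi t\big)_+ .
\end{equation}
This equals $1$ at $t=0$ and has at most six terms, so $|D_t|\le1+12\pi t$.

A wall inside the disc of radius $\rho$ contributes at most $\pi\rho^2$. If an
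excursion leaves this disc, it belongs to one wall $\gamma^+\in{\cal S}^+$ and
one wall $\gamma^-\in{\cal S}^-$. These coincide outside the disc, and so do
their interiors. Hence $\sigma_{\gamma^+}=\sigma_{\gamma^-}$, and their two terms
in (\ref{area}) cancel up to $\pi\rho^2$. \eop

To estimate the damage at one given point, we must know how often the moving
walls come back to where the initial ones were. Let $L=\sqrt t$, fix an integer
$m\ge2$ and put $q=L^{1/m}$. For $0\le i\le m-2$, say that a point $x$ is of
{\em type $i$} if
\begin{itemize}
\item four pieces of initial wall cross $2<|y-x|<q^i$ (no condition if $i=0$);
\item two pieces of initial wall cross $2<|y-x|<L$;
\item at time $t$, some wall passes within $q^{i+2}$ of $x$.
\end{itemize}

\head{Proposition 5.2.} {\it For fixed $m$ and $\eps>0$, the origin is of type
$i$ with probability at most $KL^{-5/4+\eps+5/m}$.}\medskip

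This is proved in appendix~B.

\head{Theorem 3.} {\it As $t\to\infty$,}
\begin{equation}\label{fh}
C(t,0;0)=t^{-5/8+o(1)},\qquad
\int C(t,0;\rr)\,\D^2\rr\asymp t\,\pi_4(1,\sqrt t\,)=t^{3/8+o(1)}.
\end{equation}
{\it Hence $\lambda=5/4$.}

\medskip\noindent{\bf Proof.} {\it Upper bounds.} The integral equals $\E|D_t|$.
By Proposition~5.1, (P1) and (P2), and with $r$ running over powers of $2$,
\[
\E|D_t|\le K\sum_{r\le L}r^2\pi_4(1,r)
\le K\pi_4(1,L)\sum_{r\le L}r^2(L/r)^{3/2}\le KL^2\pi_4(1,L).
\]

Now suppose $0\in D_t$ and $q^i<\rho\le q^{i+1}$, with $i\le m-2$. By
(\ref{dam}), some wall of ${\cal S}^+\cup{\cal S}^-$ is alive, so an excursion
goes beyond distance $L$. Since $|D_t|\le K\rho^2$, for large $t$ the set $D_t$
does not contain $B(0,q^{i+2})$. One of $\sigma^\pm(\cdot,t)$ therefore changes
sign in this disc. So the origin is of type $i$ for at least one of the two
initial states. Each of these is the actual state with probability $1/2$, whence
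\[
C(t,0;0)\le\pi_4(2,L/q)+2\sum_{i=0}^{m-2}\Prob(0\text{ is of type }i)
\le KL^{-5/4+\eps+5/m}.
\]
Here $\eps$ and $m$ are arbitrary.

\medskip\noindent{\it Lower bounds.} Remove from the unit disc a thin slit around
the segment $[-\frac12,1]$ of the horizontal axis. Inside what remains, take a
smooth Jordan domain $U$, symmetric about this axis, with $|U|>\frac89\pi$. At
time $t_0=4/9$ its flow $U_{t_0}$ is non-empty, connected and symmetric, and it
lies in $B(0,\frac13)$. So $U_{t_0}$ contains a point $p$ of the axis, and $p$
lies in the slit. The vertical line through $p$ divides the unit disc into a left
and a right part, each of area less than $0.72\pi$.

Magnify this picture by $\sqrt{t/t_0}$ and move $p$ to the origin. Let $\cal E$
be the event that four alternating arms start at neighbours of $H_0$, leave a
small disc contained in the slit, and continue along thin tubes as follows.
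\begin{itemize}
\item The plus arms run up and down the vertical line, across the whole disc.
They are joined to a plus path which starts just above the origin, follows the
upper edge of the slit to the right, goes round the disc and returns along the
lower edge. This path stays outside $U$.
\item One minus arm runs to the right along the middle of the slit. It joins a
minus circuit which closely surrounds all the plus paths.
\item The other minus arm runs to the left. It joins a minus circuit which
closely follows, from inside, the boundary of the left part.
\end{itemize}
By (P3), $\Prob({\cal E})\ge c\,\pi_4(1,L)$.

Suppose $\cal E$ occurs. When $H_0$ is plus, the outer boundary $\gamma^+$ of its
cluster touches $H_0$ and encloses $U$. Any other wall of ${\cal S}^+$ bounds a
hole of this cluster. It thus lies in one of the regions into which $H_0$ and the
plus paths divide the interior of the outer circuit. When $H_0$ is minus, its
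cluster contains both minus circuits. Every wall of ${\cal S}^-$ then bounds a
hole which lies inside the inner circuit or between the two circuits.

For thin tubes, each of these regions has area less than $0.8\pi<2\pi t_0$ before
magnification. So $\gamma^+$ is the only wall in (\ref{dam}) which is alive at
time $t$, and $D_t=\Omega_t(\gamma^+)$. By (F2) this set contains the magnified
copy of $U_{t_0}$. In particular $0\in D_t$ and $|D_t|\ge ct$. Both lower bounds
follow. \eop

\noindent{\bf Remark.} The exponent $\lambda$ is thus the four-arm exponent of
percolation. An initial spin is remembered when it decides whether two domains of
size $\sqrt t$ are connected. The upper bounds show that the far more numerous
spins which decide smaller connections do not change the exponent.

\section{The response function and Schr\"odinger-invariance}

A magnetic field $h$ adds a term $h$ to the normal velocity, directed from the
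plus to the minus phase. A pulse $\eps h(x)\delta(t-s)$ displaces the walls by
$\eps h$ at time $s$. To first order in $\eps$, the later displacement is
$\eps u$, where $u$ solves (\ref{lin}) with $u=h$ at time $s$. The order
parameter then changes by the measure $2\eps u\,\D\ell$ on the walls. The
response function is the average of this linear response over the initial states.

\head{Definition 3.} {\it Let $G_\gamma(t,y;s,x)$ be the fundamental solution of
(\ref{lin}). The {\em response function} is the measure $R(t,s;\D\rr)$ given by
\[
\int\phi(\rr)\,R(t,s;\D\rr):=2\,\nu\Big(\one_{T>t}\int_{\gamma_t}\!\int_{\gamma_s}
G_\gamma(t,y;s,x)\,\phi(y-x)\,\D\ell(x)\,\D\ell(y)\Big).
\]
Its total mass is denoted by $\chi(t,s)$.}

\head{Theorem 4.} {\it
(i) For $t\ge s\ge s_0$ one has
\begin{equation}\label{chi}
\chi(t,s)=2n(t,s)\asymp s^{-1/2}\pi_2(\sqrt s,\sqrt t\,)=s^{-1/2}(t/s)^{-1/8+o(1)},
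\end{equation}
where $o(1)$ refers to $t/s\to\infty$.

\noindent(ii) Let $\xi$ be a real standard Gaussian variable. For every integer
$m\ge1$ and every $S\ge s_0$ there is an $s\in[S,2S]$ such that, with
$t=2^{1/m}s$,
\begin{equation}\label{prof}
\left|\frac1{\chi(t,s)}\int\phi\Big(\frac{|\rr|}{\sqrt{2(t-s)}}\Big)R(t,s;\D\rr)
-\E\,\phi(|\xi|)\right|\le\frac K{\sqrt m}
\end{equation}
for all $1$-Lipschitz functions $\phi$ with $|\phi|\le1$. The constant $K$ is
absolute.}

\medskip\noindent{\bf Proof.} Equation (\ref{lin}) conserves $\int u\,\D\ell$.
Hence $\chi=2n(t,s)$, and (i) follows from Theorem~1.

For (ii) we use a stochastic representation of the flow of the kind introduced in
\cite{ST}. Choose a wall and a point on $\gamma_t$ according to the measure
$\nu\otimes\D\ell$, normalized by $n(t)$. From this point run backwards in time
the diffusion along the moving wall with generator $\partial_\ell^2$. For
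$0\le v\le h:=t-s$, let $Z_v$ be its position in the plane at time $t-v$, and let
$\theta_v,\kappa_v$ be the tangent angle and the curvature there. Both $X$ and
$\theta$ solve the heat equation on the wall. It\^o's formula therefore gives
\[
\D Z_v=\sqrt2\,(\cos\theta_v,\sin\theta_v)\,\D W_v,\qquad
\D\theta_v=\sqrt2\,\kappa_v\,\D W_v,
\]
with a {\em one-dimensional} Brownian motion $W$.

Put $Q=\int_0^h\kappa_v^2\,\D v$. By the Feynman-Kac formula, $R/2n(t)$ is the
law of $Z_0-Z_h$ weighted by $e^Q$. Comparing total masses, we find
\[
\E\,e^Q=1+\beta,\qquad
\beta:=\frac{n(t,s)}{n(t)}-1\le\frac{n(s)}{n(t)}-1 .
\]
Since $Q\ge0$, we have $\E Q\le\beta$ and $\E|e^Q/(1+\beta)-1|\le2\beta$.
Moreover $\E(\theta_v-\theta_0)^2\le2\E Q\le2\beta$, so that
\[
\E\big|Z_h-Z_0-\sqrt2\,(\cos\theta_0,\sin\theta_0)W_h\big|^2\le4h\beta.
\]
The left-hand side of (\ref{prof}) is thus at most $2\beta+\sqrt{2\beta}$.

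Finally, $n(S)/n(2S)\le K$ by Theorem~1. Among the times $s=2^{j/m}S$ with
$0\le j<m$, there is one with $n(s)/n(2^{1/m}s)\le K^{1/m}$. For this time
$\beta\le K'/m$. \eop

\head{Corollary.} {\it There is no uniformly bounded family $(\Phi_y)_{y>1}$ of
probability densities on the plane with the following property: for each $y$, the
law of $\rr/\sqrt{(y-1)s}$ under $R(ys,s;\D\rr)/\chi(ys,s)$ converges to $\Phi_y$
as $s\to\infty$. In particular, the response is not asymptotically of the form
(\ref{lsi}), whatever the exponents and the mass ${\cal M}>0$.}

\medskip\noindent{\bf Proof.} Take $\phi(x)=(\eps-x)_+$ for $x\ge0$, with
$\eps<1$. Then $\E\phi(|\xi|)\ge c\eps^2$. Against a bounded density on the
plane, the corresponding integral is at most $K\eps^3$. Choose $\eps$ small, then
$m$ large, and let $S\to\infty$ in (\ref{prof}) with $y=2^{1/m}$. This is a
contradiction. \eop

We add three comments.
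\begin{enumerate}
\item For a scalar field, the Gaussian factor in (\ref{lsi}) follows from
covariance under $Y_{1/2}$ alone. It is therefore already Galilei-invariance
which fails. A perturbation diffuses along a wall rather than in the plane, and
averaging over the direction of the wall does not restore a two-dimensional
Gaussian.
\item The translation-invariant two-point functions of spinors and superfields in
\cite{HU}, computed there in one space dimension, differ from the scalar one by
polynomial factors. The corollary excludes profiles of this kind as well.
\item The usual scaling form gives $\chi\sim s^{-a}(t/s)^{1-\lambda_R/2}$ for
$t\gg s$. Reading the exponents off (\ref{chi}), we obtain $a=1/2$, as expected,
but $\lambda_R=9/4\ne\lambda$. The reason is that an infinitesimal field acting
at a positive time cannot reconnect walls, whereas reversing an initial spin can.
\end{enumerate}

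\section{Conclusions}

For the sharp-interface model of phase-ordering in the plane, we have proved the
growth law and the existence of a scale-invariant limit of all spin correlators.
The autocorrelation exponent takes the Fisher-Huse value $5/4$. The response
function is not Galilei-covariant. Translation-, rotation- and scale-invariance
with $z=2$, together with a local equation of motion, therefore do not imply
Schr\"odinger-invariance. The symmetry question of \cite{HU} has a negative
answer for this model.

Two limitations should be stated. First, the theorems concern motion by curvature
from independent spins on the triangular lattice. In the Glauber-Ising model and
in the Allen-Cahn equation, walls can reconnect at microscopic distances, and
nothing is proved here about those models. Reconnections are likely to matter for
$\lambda_R$ in particular. Second, $\lambda$ has been obtained in its original
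sense, from the correlation with the initial state. We expect the same exponent
in the two-time scaling function, $F(y,0)=y^{-5/8+o(1)}$, but have only shown
that $F(y,0)$ tends to zero.

\appendix
\section*{Appendix A. Stability of the flow}
\setcounter{equation}{0}\renewcommand{\theequation}{A\arabic{equation}}

We prove Proposition~4.1. The tool is the classical normal form of a curve
relative to a triangulation, with the swept area kept under control. All curves
are polygonal.

Suppose an arc of a loop is replaced by another arc with the same ends, and the
two arcs bound a region $V$ which the loop does not enter. Then the old and new
interiors are nested. By (\ref{nest}), this {\em move} costs at most $|V|$ in the
pseudo-distance $\Delta$.

\subsection*{A.1 Changing a loop inside a disc}

Let two loops coincide outside the interior of a polygonal disc $P$. Suppose each
meets this interior in $j$ cross-cuts with distinct endpoints, paired in the same
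way. Then
\begin{equation}\label{surg}
\Delta(\gamma,\gamma')\le2j\,|P|.
\end{equation}
Indeed, some two paired endpoints bound an arc $I$ of $\partial P$ which contains
no other endpoint. In each loop, the corresponding cross-cut bounds with $I$ a
region free of the other cross-cuts. Choose a new cross-cut with the same ends,
so close to $I$ that it lies in both regions. One move in each loop makes both
follow it. Remove from $P$ the part between $I$ and the new cross-cut, and use
induction on $j$.

\subsection*{A.2 One triangulation}

Consider a tiling by equilateral triangles of side $r$, and a loop $\gamma$ in
general position which crosses the edges $N(\gamma)$ times. Suppose an arc of
$\gamma$ inside a triangle has both ends on the same edge. An innermost such arc
can be pushed just across that edge. This move costs at most $r^2$ and passes
over no vertex. It deletes two crossings and leaves the others in place.

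After at most $N(\gamma)/2$ moves we reach a {\em normal} loop $\Gamma$, in which
every arc cuts off a corner of its triangle. Its crossings describe the
non-backtracking closed path in the dual graph that represents the homotopy class
of $\gamma$. Homotopic normal loops therefore cross each edge equally often. If
they cross no edge, each lies in a triangle and $\Delta\le2r^2$.

Otherwise they have the same number of arcs at each corner of each triangle,
since these numbers are determined by the crossing numbers of the three sides.
Straighten all arcs, using (\ref{surg}) in each triangle. Then, for each edge in
turn, move the crossing points of one loop to those of the other, using
(\ref{surg}) in the two adjacent triangles. Each triangle is used four times. For
any two loops in general position which are homotopic in the complement of the
vertices, we conclude that
\begin{equation}\label{one}
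\Delta(\gamma,\gamma')\le Kr^2\big(N(\gamma)+N(\gamma')+1\big).
\end{equation}

Next we claim that
\begin{equation}\label{word}
N(\Gamma)\le6\,M(\gamma,r/4).
\end{equation}
An arc of $\gamma$ of diameter at most $r/4$ can meet neither two disjoint edges
nor all three sides of a triangle. The edges which it meets thus share a vertex
$v$. Its surviving crossings are consecutive on $\Gamma$. If there were seven of
them, $\Gamma$ would cut off all six corners at $v$. The arcs closest to $v$ in
these corners would then form a closed curve, necessarily all of $\Gamma$, and
$\Gamma$ would have only six crossings. This proves (\ref{word}).

\subsection*{A.3 All scales}

Let $\Gamma_j$ be the normal loop obtained from $\gamma$ for ${\cal T}_j$. The
vertices and edges of ${\cal T}_j$ are contained in those of ${\cal T}_{j+1}$.
Hence $\Gamma_{j+1}$ is homotopic to $\Gamma_j$ in the complement of the vertices
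of ${\cal T}_j$, and it crosses ${\cal T}_j$ no more often than it crosses
${\cal T}_{j+1}$. By (\ref{one}) and (\ref{word}),
\[
\Delta(\Gamma_j,\Gamma_{j+1})\le K4^{-j}M(\gamma,2^{-j-3}).
\]
The fixed polygon $\gamma$ crosses ${\cal T}_j$ only $O(2^j)$ times, so
$\Delta(\gamma,\Gamma_j)\to0$ by (\ref{one}). Summing over $j\ge k$ gives
$\Delta(\gamma,\Gamma_k)\le KS_k(\gamma)$, and likewise for $\gamma'$. Since
$\Gamma_k$ and $\Gamma_k'$ are homotopic, a last application of (\ref{one}) and
(\ref{word}) completes the proof. \eop

\section*{Appendix B. Returns of the walls to their initial positions}
\setcounter{equation}{0}\renewcommand{\theequation}{B\arabic{equation}}

We prove Proposition~5.2. The walls at time $t$ depend on the initial state, so
we need a count which holds simultaneously along all nearly straight curves. The
numbers $m$ and $\eps<1/4$ are fixed, and $L=q^m$ is large.

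\subsection*{B.1 A uniform count of arm events}

For $0\le k<m$ put $r=q^k$. Call a point $z\in r\Z^2$ {\em $j$-marked} if $j$
pieces of initial wall cross $3r<|y-z|<qr/2$. Let $\cal G$ be the event that, for
every $k<m$ and every $z'\in q^{k+1}\Z^2\cap B(0,3L)$,
\begin{itemize}
\item the disc $B(z',2qr)$ contains at most $q^{3/4+\eps}$ points of $r\Z^2$
which are $4$-marked;
\item its intersection with any strip of width $20r$ contains at most
$q^{3/4+\eps}$ points of $r\Z^2$ which are $2$-marked.
\end{itemize}
We claim that $\Prob({\cal G})\ge1-KL^{-2}$.

We use a moment estimate of a kind familiar in percolation \cite{Ngu}. Take
points $z_1,\ldots,z_p$ of $r\Z^2$. Let $d_1=qr$, and let $d_l$ be the distance
from $z_l$ to $\{z_1,\ldots,z_{l-1}\}$, truncated to $[r,qr]$. Then
\begin{equation}\label{mom}
\Prob(z_1,\ldots,z_p\text{ are }j\text{-marked})
\le K_p\prod_{l=1}^p(r/d_l)^{\alpha_j-\eps/2}.
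\end{equation}
To see this, subdivide $[r,qr]$ at the mutual distances of the points. Consider
one of the resulting intervals $[u,v]$, with $v>100u$. The points fall into
groups of diameter at most $u$ which are at least $v$ apart. The number of groups
is $\#\{l:d_l\ge v\}$. Draw the annulus with radii $5u$ and $v/5$ about one point
of each group, and do this for all such intervals. These annuli meet disjoint
sets of hexagons, and each is crossed by $j$ pieces of wall. Given the shift,
independence and (P2) yield (\ref{mom}). The intervals with $v\le100u$ only
affect $K_p$.

Now sum (\ref{mom}) successively over $z_p,\ldots,z_1$. For $j=4$ and a disc,
each sum is at most $K_pq^{2-5/4+\eps/2}$. For $j=2$ and the intersection of the
disc with a strip of width $30r$, each sum is at most $K_pq^{1-1/4+\eps/2}$. In
both cases, the number of marked points has $p$-th moment at most
$K_pq^{p(3/4+\eps/2)}$. It exceeds $q^{3/4+\eps}$ with probability at most
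$K_pq^{-p\eps/2}$.

Within one disc, each strip of width $20r$ is contained in one of $Kq^2$ fixed
strips of width $30r$. So at most $KL^2q^2$ sets have to be considered, and the
claim follows by taking $p$ large.

\subsection*{B.2 Points of type $i$}

Cut each wall at time $t$, in a translation-covariant way, into arcs of length at
most $L$ on which $\int|\kappa|\,\D\ell\le1/q$. At most $1+\LL_t/L+q\Theta_t$
arcs are needed. Since $\Theta_t\ge2\pi$ for a wall which is alive, Theorem~1
shows that the mean number of arcs per unit area is at most $Kq/L^2$. On average,
at most $Kq$ of them meet $B(0,2L)$.

Assume that $\cal G$ occurs and fix one arc. We bound the area of the set of
points $x\in B(0,L)$ of type $i$ which lie within $q^{i+2}$ of this arc. Let
$z_k$ be a point of $q^k\Z^2$ nearest to $x$, for $0\le k\le m$. Then
$|z_k-z_{k+1}|<2q^{k+1}$. The number of choices for $z_m$ is bounded. Given
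$z_{k+1}$, we count the choices for $z_k$.
\begin{itemize}
\item If $k\ge i+2$, then $z_k$ is $2$-marked and lies within $2q^k$ of the arc.
The tangent of the arc turns by at most $1/q$. So the part of the arc in
$B(z_{k+1},4q^{k+1})$ lies within $8q^k$ of a line, and $z_k$ lies in a strip of
width $20q^k$. There are at most $q^{3/4+\eps}$ choices.
\item If $k=i$ or $k=i+1$, there are at most $Kq^2$ choices.
\item If $k<i$, then $z_k$ is $4$-marked. There are at most $q^{3/4+\eps}$
choices.
\end{itemize}
Each $z_0$ accounts for unit area, so the area in question is at most
$Kq^4L^{3/4+\eps}$. Summing over the arcs and using stationarity, we obtain
\[
\pi L^2\,\Prob(0\text{ is of type }i)\le Kq\cdot q^4L^{3/4+\eps}
+\pi L^2\big(1-\Prob({\cal G})\big).
\]
Since $q=L^{1/m}$, this is the assertion. \eop

\begin{thebibliography}{99}\small
\bibitem{AB} M. Aizenman and A. Burchard, Duke Math. J. {\bf 99} (1999) 419.
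\bibitem{AC} S.M. Allen and J.W. Cahn, Acta Metall. {\bf 27} (1979) 1085.
\bibitem{ABCS} J.J. Arenzon, A.J. Bray, L.F. Cugliandolo and A. Sicilia,
Phys. Rev. Lett. {\bf 98} (2007) 145701.
\bibitem{BBK} L. Berthier, J.-L. Barrat and J. Kurchan, Eur. Phys. J. B {\bf 11} (1999) 635.
\bibitem{Bray} A.J. Bray, Adv. Phys. {\bf 43} (1994) 357.
\bibitem{CN} F. Camia and C.M. Newman, Commun. Math. Phys. {\bf 268} (2006) 1.
\bibitem{EH} K. Ecker and G. Huisken, Invent. Math. {\bf 105} (1991) 547.
\bibitem{FH} D.S. Fisher and D.A. Huse, Phys. Rev. B {\bf 38} (1988) 373.
\bibitem{GH} M. Gage and R.S. Hamilton, J. Differential Geom. {\bf 23} (1986) 69.
\bibitem{Gray} M.A. Grayson, J. Differential Geom. {\bf 26} (1987) 285.
\bibitem{HLR} M. Hairer, K. L\^e and T. Rosati, Probab. Theory Relat. Fields {\bf 186} (2023) 957.
\bibitem{Henk94} M. Henkel, J. Stat. Phys. {\bf 75} (1994) 1023.
\bibitem{Henk02} M. Henkel, Nucl. Phys. B {\bf 641} (2002) 405.
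\bibitem{HP} M. Henkel and M. Pleimling, Phys. Rev. E {\bf 68} (2003) 065101(R).
\bibitem{HPGL} M. Henkel, M. Pleimling, C. Godr\`eche and J.-M. Luck,
Phys. Rev. Lett. {\bf 87} (2001) 265701.
\bibitem{HU} M. Henkel and J. Unterberger, {\it Supersymmetric extensions of
Schr\"odinger-invariance}, Nucl. Phys. B {\bf 746} (2006) 155, math-ph/0512024.
\bibitem{Kest} H. Kesten, Commun. Math. Phys. {\bf 109} (1987) 109.
\bibitem{KO} R.V. Kohn and F. Otto, Commun. Math. Phys. {\bf 229} (2002) 375.
\bibitem{LST} H. Lacoin, F. Simenhaus and F.L. Toninelli, J. Eur. Math. Soc. {\bf 16} (2014) 2557.
\bibitem{Lauer} J. Lauer, Geom. Funct. Anal. {\bf 23} (2013) 1934.
\bibitem{LM} F. Liu and G.F. Mazenko, Phys. Rev. B {\bf 44} (1991) 9185.
\bibitem{Maz} G.F. Mazenko, Phys. Rev. E {\bf 69} (2004) 016114.
\bibitem{Naka} Y. Nakayama, {\it Lecture notes on OpenAI paper ``Scale and conformal
symmetry in four-dimensional operational quantum field theory''}, arXiv:2611.39283.
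\bibitem{Ngu} B.G. Nguyen, J. Stat. Phys. {\bf 50} (1988) 715.
\bibitem{Nolin} P. Nolin, Electron. J. Probab. {\bf 13} (2008) 1562.
\bibitem{PH} A. Picone and M. Henkel, Nucl. Phys. B {\bf 688} (2004) 217.
\bibitem{Smir} S. Smirnov, C. R. Acad. Sci. Paris S\'er. I {\bf 333} (2001) 239.
\bibitem{SW} S. Smirnov and W. Werner, Math. Res. Lett. {\bf 8} (2001) 729.
\bibitem{ST} H.M. Soner and N. Touzi, Ann. Probab. {\bf 31} (2003) 1145.
\end{thebibliography}

\end{document}
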